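\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\PP{\mathbb{P}}
\def\AA{\mathbb{A}}
\def\QQ{\mathbb{Q}}
\def\pp{\mathfrak{p}}
\def\nn{\mathfrak{n}}
\def\cZ{\mathcal{Z}}
\let\phi=\varphi
\let\epsilon=\varepsilon

\begin{document}

\title{On the equations of a rational quartic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero every smooth rational quartic in $\PP^3$, Macaulay's curve included, is shown to be the intersection of two surfaces.
\end{abstract}

\maketitle

\section{Introduction}

A curve in $\PP^3$ is a set-theoretic complete intersection if it is the zero set of two \emph{homogeneous} polynomials. It is a classical question whether every irreducible curve has this property, and the standard test case is Macaulay's curve $(s^4:s^3t:st^3:t^4)$. Hartshorne \cite{H} found two equations for it in each positive characteristic; see also Ferrand \cite{F} and Moh \cite{M}. Since the coordinate ring of this curve has depth one, his theorem shows that the radical of a complete intersection need not be Cohen-Macaulay. This is the example from which Herzog, Takayama and Terai \cite{HTT} start their comparison of an ideal with its radical.

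In characteristic zero the case of Macaulay's curve has remained open, see \cite{HH, HP1}. Arithmetically Cohen-Macaulay monomial curves in $\PP^3$ are set-theoretic complete intersections \cite{RV}, but the results on the quartic point the other way. Neither surface can be binomial \cite{T} or cubic \cite{CG}, and further restrictions are given in \cite{E, HH, J}. Under hypotheses on the singularities of the two surfaces, Jaffe \cite{J} proved that a smooth set-theoretic complete intersection of degree $d$ and genus $g$ satisfies $d\leq g+3$, and he raised the possibility that this is always so in characteristic zero. We prove here that the two surfaces exist, for Macaulay's curve and for every other smooth rational quartic (Theorem~\ref{main}).

Like the proofs in positive characteristic, ours takes place on a cone over a cuspidal plane curve. On such a cone there is an additive obstruction to cutting out a multiple of the curve by one equation; compare the class group computations in \cite{HP}. Multiplication by $p$ kills this obstruction in characteristic $p$, while no multiple kills it in characteristic zero. We therefore allow the equation to have poles along an auxiliary curve. In Section~2 we show that the poles can be removed if the auxiliary curve comes from a suitable complete intersection. The device is familiar from liaison \cite{PS}: one writes a power of the equation of the cone as a $2\times 2$ determinant and passes from one row to the other. In Section~3 we construct the required complete intersection.

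\section{The criterion}

Let $K$ be an algebraically closed field of characteristic zero, let $R=K[x,y,z,w]$, and put
\[
F=y^3-x^2z.
\]
A \emph{form} is a homogeneous element of $R$, and $\cZ(\cdot)$ denotes the zero set in affine space. Let $B=K[s,t,w]$, graded by $\deg s=\deg t=1$ and $\deg w=3$. We write $f\mapsto \bar f$ for the homomorphism $R\to B$ given by
\[
x\mapsto s^3,\qquad y\mapsto s^2t,\qquad z\mapsto t^3,\qquad w\mapsto w.
\]
Its kernel is $(F)$. Its image $A$ is spanned by the monomials $s^it^jw^l$ with $3\mid i+j$ and $i\neq 1$. Thus a homogeneous element of $B$ lies in $A$ if and only if its degree is divisible by $3$ and it has no term linear in $s$.

The corresponding map $\pi\colon\AA^3\to\AA^4$ is finite with image $\cZ(F)$. For a nonconstant homogeneous $g\in B$ we let $C(g)\subset\PP^3$ be the curve whose affine cone is $\pi(\cZ(g))$.

If $f=f_0+f_1s+f_2s^2+\cdots\in B$ with $f_i\in K[t,w]$ and $f_0\neq 0$, we set
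\[
\theta(f)=f_1/f_0\in K(t,w).
\]
Then $\theta(ff')=\theta(f)+\theta(f')$, and $\theta(f)=0$ for $f\in A$. This is the obstruction mentioned in the introduction.

We first place the quartics on the cone $F=0$. There will be two cases, to which we attach the following data:
\[
\begin{array}{llll}
\text{Case I:} & \nn=(s,t), & \theta_0=w/t^4, & \lambda=0;\\[2pt]
\text{Case II:} & \nn=(s,tw), & \theta_0=t^2/w+3\lambda/t,\quad & \lambda\in\{0,1\}.
\end{array}
\]

\begin{Lemma}
\label{normal}
Let $C\subset\PP^3$ be a smooth rational quartic. One can choose one of the two cases, and the value of $\lambda$, so that the following holds. For every integer $N\geq 1$ there is a homogeneous $g\in\nn$ of degree $4$, not divisible by $s$, such that $N\theta(g)=\theta_0$ and $C(g)$ is projectively equivalent to $C$. For Macaulay's curve one can choose Case~{\rm I} and $g=t^4+sw/N$.
\end{Lemma}

\begin{proof}
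The curve $C$ lies on a smooth quadric \cite[Exercise IV.6.1]{H1}, where it has type $(1,3)$. So it is the graph of a map $(f_0:f_1)\colon\PP^1\to\PP^1$ of degree $3$, and it is parametrized by $sf_0,tf_0,sf_1,tf_1$.

Suppose that all ramification indices greater than $1$ are equal to $3$. By the Hurwitz formula there are two ramification points. We may then take $f_0=s^3$ and $f_1=t^3$, so that $C$ is Macaulay's curve. For $g=t^4+sw/N$ the curve $C(g)$ is $(s^4:s^3t:st^3:-Nt^4)$, and $N\theta(g)=w/t^4$.

Otherwise some fibre consists of a double point and a simple point. We may then assume that $f_0=s^2l$ with $l=t+cs$. Since $s\nmid f_1$, we may also assume, after adding a multiple of $s$ to $t$, that $f_1\equiv t^3\bmod s^2$. The linear system of $C$ is now spanned by $s^3l$, $s^2tl$, $t^3l$ and $sf_1$. Hence $C$ is projectively equivalent to $C(g_0)$, where $g_0=lw-sf_1$ is irreducible and $\theta(g_0)=c/t-t^2/w$.

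For $\mu,\kappa\in K^*$ let $g=g_0(\mu s,t,\kappa w)$. Then $g\in(s,tw)$, the curve $C(g)$ is the image of $C(g_0)$ under a diagonal automorphism of $\PP^3$, and
\[
\theta(g)=\mu c/t-(\mu/\kappa)\,t^2/w.
\]
Take $\lambda=0$ if $c=0$, and $\lambda=1$ otherwise. Then choose $\mu\neq0$ with $\mu c=3\lambda/N$, and let $\kappa=-\mu N$.
\end{proof}

The next result removes the poles. In its statement the auxiliary curve is $C(M)$, and the equation with poles is $g^N/M$.

\begin{Proposition}
\label{criterion}
Let $S,Y\in R$ be nonconstant forms with $F\nmid S$ and $\cZ(S,Y)=\cZ(S,F)$, and let $L\geq 1$ be an integer. Suppose that for each minimal prime $\pp$ of $(S,F)$ there are an integer $a(\pp)\geq 1$ and units $\epsilon,u$ of $R_\pp$ with
\begin{equation}
\label{local}
Y=\epsilon F^{a(\pp)L}+uS^{a(\pp)}.
\end{equation}
Let $r$ be a common multiple of the $a(\pp)$. Write $\bar Y=ZM$, where every irreducible factor of $Z$ divides $\bar S$ and $M$ is coprime to $\bar S$. Let $g\in B$ be nonconstant and homogeneous, let $N\geq 1$, and assume:
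\begin{enumerate}
\item[(a)] $g^N\in(\bar S^{4r},M)$;
\item[(b)] $s^2\mid Z$, $s\nmid g$, and $N\theta(g)=\theta(M)$;
\item[(c)] $N\deg g+\deg Z=3(6rL+2r\deg S-\deg Y)$.
\end{enumerate}
Then $C(g)$ is the zero set of two forms, of degrees $12rL-2\deg Y$ and $6rL+2r\deg S$.
\end{Proposition}

\begin{proof}
Put $k=rL$ and $T=S^r$. The ideal $(T,Y)$ is a complete intersection, so its associated primes are the minimal primes $\pp$ of $(S,F)$. By (\ref{local}),
\[
F^k\equiv(-u/\epsilon)^{r/a(\pp)}\,T \pmod{YR_\pp}
\]
for each of them. Hence there are forms $V$ and $W$ with
\begin{equation}
\label{det}
F^k=VT+WY.
\end{equation}
Since $T$ is regular modulo $Y$, the same congruence shows that $V$ is a unit in each $R_\pp$. Every irreducible factor of $\bar S$ generates a prime of $B$ lying over one of these $\pp$. Therefore $\bar V$ is coprime to $\bar S$. From $\bar V\bar T=-\bar WZM$ we also see that $M$ divides $\bar V$.

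By (a) there are homogeneous $\alpha,\beta\in B$ with
\begin{equation}
\label{member}
g^N=\alpha\bar T^4+\beta M.
\end{equation}
As $s$ divides $\bar S$, we have $g^N\equiv\beta M\bmod s^2$, and (b) gives $\theta(\beta)=0$. So neither $\beta$ nor $\alpha Z$ has a term linear in $s$. By (c) their degrees are divisible by $3$. Hence there are forms $H_1,H_2$ with $\bar H_1=\alpha Z$ and $\bar H_2=\beta$, and then
\begin{equation}
\label{HH}
\bar H_1\bar T^4+\bar H_2\bar Y=g^NZ.
\end{equation}
Condition (c) says that $\deg H_1=2\deg V-\deg Y$. Thus
\[
P=V^2+H_1Y\qquad\text{and}\qquad Q=T^4(V^2-H_1Y)+4T^3VWY
\]
are forms. Modulo $Y^2$ we have
\[
QP\equiv T^4V^4+4T^3V^3WY\equiv(VT+WY)^4=F^{4k},
\]
so $F^{4k}=QP+Q'Y^2$ for some form $Q'$. Let $H_3=3T^2W^2-H_2$ and define
\[
G_1=Q'-H_3P,\qquad G_2=Q+H_3Y^2.
\]
These are forms of the stated degrees, and
\begin{equation}
\label{final}
F^{4k}=G_1Y^2+G_2P.
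\end{equation}

We compute their images in $B$. Since $\bar V\bar T=-\bar W\bar Y$, we have
\[
\bar Q=-3\bar T^2\bar W^2\bar Y^2-\bar H_1\bar T^4\bar Y.
\]
Now (\ref{HH}) gives $\bar G_2=-g^NZ\bar Y$, and then (\ref{final}) gives $\bar G_1=g^N\bar P/M$. That is,
\[
\bar G_1=g^N(\bar V^2/M+\alpha Z^2),\qquad \bar G_2=-g^NZ^2M.
\]

Let $q$ be an irreducible common factor of $\bar V^2/M+\alpha Z^2$ and $Z^2M$. If $q$ divided $Z$, it would divide $\bar V$, which is impossible. So $q$ divides $M$, and hence $\bar V^2/M$. It follows that $q$ divides $\alpha$, and by (\ref{member}) it divides $g$. Therefore $\cZ(\bar G_1,\bar G_2)$ is the union of $\cZ(g)$ and a closed set of dimension at most $1$.

By (\ref{final}), $\cZ(G_1,G_2)\subset\cZ(F)$. So $\cZ(G_1,G_2)$ is the union of $\pi(\cZ(g))$ and a closed set of dimension at most $1$. But by Krull's theorem every component of $\cZ(G_1,G_2)\subset\AA^4$ has dimension at least $2$. We conclude that $\cZ(G_1,G_2)=\pi(\cZ(g))$.
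\end{proof}

\section{The construction}

It remains to find $S$ and $Y$. We treat both cases of Lemma~\ref{normal} together. Put
\[
\phi=y-\lambda x,\qquad m=z-\lambda x,\qquad \tau=t-\lambda s,
\]
and
\[
S=xm^{e-1}+\phi U,\qquad D=m^{e-1}+x^{e-2}\phi,
\]
where $U$, the degree $e$ of $S$, and four further integers are given by the table
\[
\begin{array}{l|c|ccccc}
 & U & e & \nu & a & b & d\\ \hline
\text{Case I} & x^3+yzw+y^3 & 4 & 3 & 10 & 7 & 6\\
\text{Case II} & x^2+mw & 3 & 2 & 5 & 3 & 5
\end{array}
\]
Note that $a=\nu(e-1)+1$ and $d=\nu+3$. We have $\bar\phi=s^2\tau$ and $\bar S=s^\nu\tau\rho$, where
\[
\rho=\begin{cases}
t^8+st^4w+s^5t^3+s^8 & \text{in Case I},\\
\bar mw+s\bar m^2/\tau+s^6 & \text{in Case II}.
\end{cases}
\]
In both cases $\rho\equiv s^{\deg\rho}\bmod\tau$. In Case II, $\rho\equiv t^3w+st^5\bmod s^2$. Hence $\rho$ is coprime to $s\tau$, and in both cases
\begin{equation}
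\label{theta}
\theta(\rho)-(a-2)\theta(\tau)=\theta_0.
\end{equation}

Since $\lambda^3=\lambda$, we have $F\equiv-x^2m\bmod\phi$. The plane $\phi=0$ meets the surface $S=0$ in the two lines given by
\[
\pp_1=(x,y)\qquad\text{and}\qquad\pp_2=(\phi,m).
\]
These are minimal primes of $(S,F)$, lying under $(s)$ and $(\tau)$ respectively. The other minimal primes do not contain $\phi$ and lie under the factors of $\rho$. We set
\[
a_1=a(\pp_1)=2,\qquad a_2=a(\pp_2)=a,
\]
and $a(\pp)=1$ for all other minimal primes $\pp$ of $(S,F)$.

We shall work in graded subrings $O_i\subset R_{\pp_i}$. The ring $O_1$ is obtained from $R$ by inverting all forms whose class modulo $\pp_1$ is a nonzero scalar times a monomial in $z$ (Case I), or in $z$ and $w$ (Case II). The ring $O_2$ is obtained by inverting all forms whose class modulo $\pp_2$ is a nonzero scalar times a power of $x$. Thus $k_1=O_1/\pp_1O_1$ is $K[z^{\pm1},w]$ in Case I and $K[z^{\pm1},w^{\pm1}]$ in Case II, while $k_2=O_2/\pp_2O_2=K[x^{\pm1},w]$.

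Let $O_i'=O_i/(S)$. The element $F$ is regular on $O_i'$. In $O_1'$ we have
\[
\begin{array}{lll}
x=-y^2(zw+y^2)/D,\quad & F=y^3\bigl(1-yz(zw+y^2)^2/D^2\bigr) & \text{in Case I},\\[3pt]
x=-\phi U/m^2, & F=\phi^2\bigl(\phi(1-\lambda U/m^2)^3-zU^2/m^4\bigr)\quad & \text{in Case II}.
\end{array}
\]
In $O_2'$ we have $\phi=-xm^{e-1}/U$ and $D=-\phi(U-x^{e-1})/x$. Writing $\sim$ for equality up to a unit, we obtain
\begin{equation}
\label{orders}
\begin{array}{lllll}
\text{in } O_1':\quad & \pp_1O_1'=(\phi),\quad & F\sim\phi^\nu,\quad & x\in(\phi^{\nu-1});\quad & \\[3pt]
\text{in } O_2': & \pp_2O_2'=(m), & F\sim m, & \phi\sim m^{e-1}, & D\in(m^b).
\end{array}
\end{equation}
In particular,
\begin{equation}
\label{level}
\phi^\nu\sim F^{a_i-1}\quad\text{in } O_i',\qquad i=1,2.
\end{equation}

The following approximation lemma is the reason for our choice of $S$.

\begin{Lemma}
\label{approx}
Let $\eta_i\in O_i'[1/F]$ for $i=1,2$, and let $j\geq 0$. Then there is $f\in R[1/F]$ such that $f-\eta_i\in F^jO_i'$ for $i=1,2$.
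\end{Lemma}

\begin{proof}
Let $\Lambda\subset R[1/F]$ be the subring of those elements whose image in $O_i'[1/F]$ lies in $O_i'$ for $i=1,2$. We first show that the residue map $\Lambda\to k_1\times k_2$ is surjective.

In Case I we have $xz^2+y^2w=-(y^4+x^3y)/z$ in $O_1'$, and the leading term of $F$ with respect to $y$ is $y^3$. In Case II the leading terms of $x$, $F$ and $D$ in $O_1'$ with respect to $\phi$ are $-\phi w/z$, $-\phi^2w^2/z$ and $z^2$. In both cases the leading terms of $\phi$ and $F$ in $O_2'$ with respect to $m$ are $-m^{e-1}/x^{e-2}$ and $-x^2m$. Together with (\ref{orders}) this shows that the following elements belong to $\Lambda$ and have the indicated residues. In Case I:
\[
\frac{(xz^2+y^2w)^3}{F^4}\mapsto(-z^{-3},0),\qquad
\frac{x^5y}{F^3}\mapsto(0,x^{-3}).
\]
In Case II:
\[
\frac{x^{10}D^2}{F^5}\mapsto(-z^{-1},0),\qquad
\frac{x\phi}{F}\mapsto(w^{-1},0),\qquad
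\frac{x^4\phi}{F^2}\mapsto(0,-x^{-1}).
\]
Moreover $m\mapsto(z,0)$, $x\mapsto(0,x)$ and $w\mapsto(w,w)$. These residues generate the $K$-algebra $k_1\times k_2$.

Choose $\epsilon\in\Lambda$ with residue $(1,0)$, and put $\varpi=\epsilon^2\phi+(1-\epsilon)^2m$. Then $\varpi\equiv\phi\bmod\phi^2$ in $O_1'$, and $\varpi\equiv m\bmod m^2$ in $O_2'$. Correcting successively by elements of $\varpi^l\Lambda$, we see that
\[
\Lambda\longrightarrow O_1'/(\phi^l)\times O_2'/(m^l)
\]
is surjective for all $l$. Now choose $l$ with $F^l\eta_i\in O_i'$ for $i=1,2$. By (\ref{orders}) there is $f_0\in\Lambda$ with $f_0-F^l\eta_i\in F^{j+l}O_i'$ for $i=1,2$. Take $f=f_0/F^l$.
\end{proof}

We use this to extend (\ref{level}) from the surface $S=0$ to its thickening $S^a=0$.

\begin{Lemma}
\label{thick}
For every sufficiently large $L$ there is a form $Y_0$ of degree $dL$ such that
\begin{enumerate}
\item[(i)] $F$ divides $Y_0$;
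\item[(ii)] $Y_0\equiv F^L\phi^{\nu L}\bmod S$;
\item[(iii)] $Y_0\in(F^{a_iL},S^a)R_{\pp_i}$ for $i=1,2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We claim that for each $j\geq 1$ there is $E_j\in\phi^\nu+S\,R[1/F]$ with
\begin{equation}
\label{Ej}
E_j\in F^{a_i-1}O_i+S^jO_i[1/F],\qquad i=1,2.
\end{equation}
By (\ref{level}) we may take $E_1=\phi^\nu$. Suppose that $E_j=F^{a_i-1}o_i+S^j\eta_i$ with $o_i\in O_i$ and $\eta_i\in O_i[1/F]$. Lemma~\ref{approx} provides $f\in R[1/F]$ with $f-\eta_i\in F^aO_i+S\,O_i[1/F]$ for $i=1,2$. Then $E_{j+1}=E_j-S^jf$ has the required property.

The modules in (\ref{Ej}) are graded. So the component of degree $\nu$ of $E_a$ also satisfies (\ref{Ej}) with $j=a$. Write this component as $E=\phi^\nu+Sh$, and choose $l\geq1$ with $F^lh\in R$. For $L>al$ put
\[
Y_0=F^L\sum_{j=0}^{a-1}\binom{L}{j}\phi^{\nu(L-j)}(Sh)^j.
\]
This is a form of degree $(3+\nu)L=dL$ which satisfies (i) and (ii). It is congruent to $F^LE^L$ modulo $S^aR[1/F]$, and hence lies in $F^{a_iL}O_i+S^aO_i[1/F]$. Since $F$ is regular modulo $S^a$, we have $O_i\cap S^aO_i[1/F]=S^aO_i$. This proves (iii).
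\end{proof}

\begin{Lemma}
\label{Y}
There is a constant $c$ with the following property. For every sufficiently large $n$, and $L=40n+e$, there is a form $Y$ of degree $dL$ such that
\begin{enumerate}
\item[(i)] $\cZ(S,Y)=\cZ(S,F)$, and {\rm(\ref{local})} holds at every minimal prime of $(S,F)$;
\item[(ii)] $\bar Y=ZM$, where $Z=s^{2\nu}\tau^a\rho$, $M$ is coprime to $\bar S$, and $\theta(M)=\theta_0$;
\item[(iii)] $\nn^{cn}\subset(\bar S^n,M)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $f\in B$ let $f^*=f(-s,t,w)$. By the description of $A$ there are forms $\Pi_1,\Pi_2$ with
\[
\bar\Pi_1=(\tau\rho\,\tau^*\rho^*)^3,\qquad\bar\Pi_2=(s\rho)^3.
\]
Their degrees are at most $18$ and $9$. We put
\[
u_0=x^{2L}\phi^{(\nu+1)L-e},\qquad u_1=D^{70n}\,\Pi_1^n\,z^{j_1},\qquad u_2=\Pi_2^n\,x^{j_2},
\]
where $j_i$ is determined by $\deg u_i=dL-a_ie$. Since $70(e-1)+18<40d$, both $j_1$ and $j_2$ are nonnegative for large $n$. With $Y_0$ as in Lemma~\ref{thick}, define
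\[
Y=Y_0+u_0S+u_1S^2+u_2S^a.
\]
As $\bar Y_0=0$, we have $\bar Y=ZM$ with $M=M_0+M_1+M_2$, where
\[
M_0=\frac{\bar u_0}{s^\nu\tau^{a-1}},\qquad
M_1=\frac{\bar u_1\rho}{\tau^{a-2}},\qquad
M_2=\bar u_2\,s^{\nu(a-2)}\rho^{a-1}.
\]
For large $n$ these are elements of $B$, and
\begin{equation}
\label{divide}
s^{3n}\tau^n\mid M_0,\qquad \tau^n\rho^n\mid M_1,\qquad s^{3n}\rho^n\mid M_2.
\end{equation}

\medskip
Proof of (iii): By (\ref{divide}), $\bar S^n$ divides $M_iM_j$ whenever $i\neq j$. Therefore
\[
M_i^2=M_iM-\sum_{j\neq i}M_iM_j\in(\bar S^n,M),\qquad i=0,1,2.
\]
Consider the polynomials
\[
f_0=s\tau,\qquad f_1=t\,\bar D\,\bar\Pi_1,\qquad f_2=s\rho,
\]
which do not depend on $n$. All exponents in the $M_i$ grow at most linearly in $n$. So there is $c_1$, independent of $n$, such that $M_i$ divides $f_i^{c_1n}$ for each $i$.

Since $\rho\equiv s^{\deg\rho}\bmod\tau$, a common zero of $f_0$ and $f_2$ satisfies $s=0$. Modulo $s$, the polynomial $f_1$ is a power of $t$ in Case I and a monomial in $t$ and $w$ in Case II. By the Nullstellensatz, $\nn^{c_2}\subset(f_0,f_1,f_2)$ for some $c_2$. With $c=6c_1c_2$ we obtain
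\[
\nn^{cn}\subset(f_0,f_1,f_2)^{6c_1n}\subset(M_0^2,M_1^2,M_2^2)\subset(\bar S^n,M).
\]

\medskip
Proof of (ii): As $\nn$ has height $2$, (iii) shows that $M$ is coprime to $\bar S$. By (\ref{divide}), $M\equiv M_1\bmod s^2$. The element $\bar u_1$ lies in $A$ and is not divisible by $s$, so $\theta(\bar u_1)=0$. Now (\ref{theta}) yields
\[
\theta(M)=\theta(\rho)-(a-2)\theta(\tau)=\theta_0.
\]

\medskip
Proof of (i): We have $Y\equiv F^L\phi^{\nu L}\bmod S$ and $\cZ(S,\phi)\subset\cZ(S,F)$. This gives the first assertion. Next we show that
\begin{equation}
\label{inideal}
Y\in(F^{a(\pp)L},S^{a(\pp)})R_\pp
\end{equation}
for each minimal prime $\pp$ of $(S,F)$. This is clear if $a(\pp)=1$. At $\pp_1$ and $\pp_2$ the summand $Y_0$ lies in this ideal by Lemma~\ref{thick}, so it suffices to check that
\[
u_0\in(F^{2L},S)R_{\pp_1}\qquad\text{and}\qquad u_0,u_1\in(F^{aL},S^a)R_{\pp_2}.
\]
By (\ref{orders}), $u_0$ is divisible in $O_1'$ by $\phi^{(3\nu-1)L-e}$. For large $L$ this exponent is at least $2\nu L$, which proves the first inclusion.

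For the second, observe that $f\in(F^j,S)$ implies $f^i\in(F^{j(i-a)},S^a)$ for $i\geq a$. In $R_{\pp_2}$ we have $\phi\in(F^{e-1},S)$ and $D\in(F^b,S)$, again by (\ref{orders}). So we need
\[
(e-1)\bigl((\nu+1)L-e-a\bigr)\geq aL\qquad\text{and}\qquad b(70n-a)\geq a(40n+e).
\]
Both inequalities hold for large $n$, because $(e-1)(\nu+1)>a$ and $70b>40a$ in both cases. This proves (\ref{inideal}).

Now write $Y=\epsilon F^{a(\pp)L}+uS^{a(\pp)}$ with $\epsilon,u\in R_\pp$. Modulo $S$, the element $Y$ is a unit times $F^{a(\pp)L}$. This follows from (\ref{level}) if $\pp$ is $\pp_1$ or $\pp_2$, and from $\phi\notin\pp$ otherwise. Since $F$ is regular modulo $S$, $\epsilon$ is a unit. Finally, let $(q)$ be a prime of $B$ lying over $\pp$. By (ii), $\bar Y$ and $\bar S^{a(\pp)}$ have the same order along $q$. So the image of $u$ under the local homomorphism $R_\pp\to B_{(q)}$ is a unit, and hence so is $u$.
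\end{proof}

We can now prove our main result.

\begin{Theorem}
\label{main}
Let $K$ be an algebraically closed field of characteristic zero. Then every smooth rational quartic curve in $\PP^3_K$ is the zero set of two homogeneous polynomials. For Macaulay's curve $(s^4:s^3t:st^3:t^4)$ these polynomials may be chosen with rational coefficients.
\end{Theorem}

\begin{proof}
Choose the case and $\lambda$ according to Lemma~\ref{normal}. Let $n$ be large, take $L=40n+e$ and $Y$ as in Lemma~\ref{Y}, and put
\[
r=10n,\qquad N=(30n+e)(60n-d).
\]
Then $r$ is a common multiple of the $a(\pp)$. Let $g$ be the element which Lemma~\ref{normal} provides for this $N$. Note that $S$, $Y$ and $c$ do not depend on $g$. We verify conditions (a)--(c) of Proposition~\ref{criterion}.

Since $N$ grows quadratically in $n$, we may assume that $N\geq 40cn$. As $g\in\nn$, Lemma~\ref{Y}(iii) gives
\[
g^N\in(\nn^{cn})^{40}\subset(\bar S^{40n},M)=(\bar S^{4r},M),
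\]
which is (a). Condition (b) holds because $s^{2\nu}\mid Z$ and $N\theta(g)=\theta_0=\theta(M)$. For (c), we have $\deg\rho=3e-\nu-1$, and hence $\deg Z=\nu+a+3e-1=ed$. Moreover $4N=(3L+e)(6r-d)$. Therefore
\[
4N+\deg Z=3(6rL+2re-dL),
\]
as required. Thus $C(g)$ is the zero set of two forms, and the same is true of the given curve, which is projectively equivalent to it.

For Macaulay's curve, $S$ and $g=t^4+sw/N$ have rational coefficients. Lemmas~\ref{approx} and~\ref{thick} hold over $\QQ$ with the same proofs, and ideal membership descends from $K$ to $\QQ$. So $Y$, $V$, $W$, $H_1$ and $H_2$, and with them $G_1$ and $G_2$, can be chosen over $\QQ$. Rescaling $w$ by a rational number carries $C(g)$ to the standard form.
\end{proof}

Combined with Hartshorne's theorem \cite{H}, this shows that the opening example of \cite{HTT} exists in every characteristic.

\begin{Corollary}
\label{radical}
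Over any field $K$ there is an ideal $J\subset R=K[x,y,z,w]$, generated by a regular sequence of two forms, such that
\[
R/\sqrt{J}\cong K[s^4,s^3t,st^3,t^4].
\]
In particular, in every characteristic the radical of a graded complete intersection can be a toric prime ideal whose residue class ring has dimension $2$ and depth $1$.
\end{Corollary}

\begin{proof}
In characteristic zero, extend scalars from $\QQ$ in Theorem~\ref{main}. In positive characteristic, use \cite{H}.
\end{proof}

The smooth irreducible curves of degree at most $4$ in $\PP^3$ which are not complete intersections are the twisted cubics and the rational quartics. The twisted cubic is classically known to be the intersection of a quadric and a cubic. A rational quartic has $d=4$ and $g=0$ in the notation of the introduction, and it is not linearly normal. We therefore obtain:

\begin{Corollary}
Over an algebraically closed field of characteristic zero, every smooth irreducible curve of degree at most $4$ in $\PP^3$ is a set-theoretic complete intersection. A smooth set-theoretic complete intersection curve need not be linearly normal, and its degree may exceed its genus by more than $3$.
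\end{Corollary}

\begin{Remark}
The two surfaces in the proof have degrees $2L(6r-d)$ and $2r(3L+e)$, so their intersection has multiplicity $4rLN$ along the quartic. These numbers are very large, and we have not tried to reduce them. The construction uses that the curve lies on a cone over a cuspidal cubic, where the obstruction consists of the single function $\theta$. It does not decide whether every irreducible curve in $\PP^3$, or even every monomial curve, is a set-theoretic complete intersection in characteristic zero.
\end{Remark}

\end{document}
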